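\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On finite time break-up in the triple deck model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that analytic solutions of the unsteady triple deck equations can become singular in finite time. The tangential velocity and the pressure stay continuous, while the pressure gradient tends to $+\infty$ and the wall shear tends to $-\infty$, at explicit rates. There is no forcing, and the data can be monotonic and arbitrarily close to the uniform shear. More generally, near any analytic shear flow with the instability studied by Dietert and G\'erard-Varet \cite{DGV}, every absolutely convergent Fourier series is, up to a trigonometric polynomial, the final pressure of an analytic solution. Finite time break-up of interacting boundary layers was predicted on formal grounds by Smith \cite{Smith} in 1988, with a different local scaling.
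\end{abstract}

\section{Introduction}

The triple deck model describes a boundary layer that acts back on the outer inviscid flow. If $\nu$ is the inverse Reynolds number, the interaction takes place over a length $\nu^{3/8}$ and a time $\nu^{1/4}$, and its nonlinear part is confined to a wall layer of height $\nu^{5/8}$. In the variables of this layer, the equations are
\begin{equation}\label{TD}\tag{TD}
\begin{aligned}
\pa_t u+u\pa_x u+v\pa_z u-\pa_z^2u+\pa_x p&=0, &\qquad \pa_xu+\pa_zv&=0,\\
u|_{z=0}=v|_{z=0}&=0, & \lim_{z\to\infty}(u-z)&=A,\qquad p=|\pa_x|A .
\end{aligned}
\end{equation}
The velocity $(u,v)$ depends on $(t,x,z)$ with $z>0$, while the displacement $A$ and the pressure $p$ depend on $(t,x)$ only. Derivations can be found in \cite{DGV,IV}. We take $x\in\T=\R/2\pi\Z$.

The reason for this coupling is the failure of the Prandtl equation, where $p$ is prescribed, near separation. Unsteady Prandtl solutions blow up, as observed by van Dommelen and Shen \cite{VDS} and proved in \cite{EE,KVW,CGIM}. In \eqref{TD}, the pressure can adjust when the layer thickens, and one may hope that this keeps the flow regular. The prevailing view in fluid mechanics is that it does not. Building on \cite{BRS}, Smith \cite{Smith} showed by formal asymptotics that an unsteady interacting layer can break up in finite time. Either the pressure gradient becomes infinite or the pressure jumps, and in both cases the wall shear is singular. This scenario was supported by the computations of \cite{PSW}, and later theories of vortex formation at the wall start from it \cite{LWBS}.

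The rigorous theory of \eqref{TD} is recent, and in the unsteady case it is local in time. Iyer and Vicol \cite{IV} proved well-posedness for data analytic in $x$. Dietert and G\'erard-Varet \cite{DGV} showed that the linearization around certain monotonic shear flows has modes whose growth rate is proportional to the frequency. In the physics literature these modes go back to Tutty and Cowley \cite{TC}, who also raised the possibility that they lead to singularities. Around concave shear flows, the linearization is well-posed in Gevrey class $3/2$ \cite{GIM}. For the steady problem we refer to \cite{IM,DWWZ}.

\medskip\noindent
Can an analytic solution of \eqref{TD} really break up? To our knowledge, no singularity has been shown to form in this system. The blow-up proofs quoted above, like those for the hydrostatic Euler equations \cite{CINT,Wong}, restrict the solution to a vertical line on which $u$ does not depend on $z$. The condition $u\sim z$ excludes such a line.

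We show that break-up does occur. For each $\alpha\in(0,\frac12)$, we construct analytic solutions on an interval $[0,T)$ such that $u-z$ and $p$ remain bounded, while
\[
\pa_xp(t,0)\asymp (T-t)^{\alpha-1},\qquad -\pa_zu(t,0,0)\asymp (T-t)^{\alpha-\frac12}\qquad\text{as }t\to T .
\]
The initial flow can be taken monotonic. It then develops back flow at the wall while still analytic, and the reversed wall shear becomes infinite.

The idea of turning a linear ill-posedness into a singularity, by prescribing the unstable modes at the final time, comes from the theory of vortex sheets. It is due to Duchon and Robert \cite{DR} and to Caflisch and Orellana \cite{CO}. It was extended to non-hyperbolic systems in one space dimension by Albritton and Ogden \cite{AO}. System \eqref{TD} presents other difficulties. It is irreversible, it has a continuum of neutral modes with unbounded speeds, and the pressure term costs two derivatives. Moreover, in the regime where the wall shear blows up, the term $v\pa_zu$ is too singular to be treated as a perturbation. The next section explains how we deal with these points.

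\section{Results and strategy of proof}

We start from a profile $V_s(z)=z+U_s(z)$ with the following properties.
\begin{itemize}
\item[(H1)] $U_s$ is real on $\R$, odd, and holomorphic in a strip around $\R$, where $|U_s'(z)|\le Ce^{-2\beta|\Re z|}$ for some $\beta>0$. We set $A_s=U_s(+\infty)$.
\item[(H2)] The function
\[
I(\mu)=\int_0^\infty\frac{\dd z}{(V_s(z)-\mu)^2}
\]
has a zero $\mu_*$ with $\Im\mu_*>0$.
\end{itemize}
Since $\mu I(\mu)$ is the function $\Phi_\infty$ of \cite{DGV}, (H2) is the instability condition of that paper. The zero need not be simple or the most unstable one, and $V_s$ need not be monotonic. Examples are given in Section \ref{sec:couette}. The solution of \eqref{TD} issued from $V_s$ is the shear flow
\[
\bar u(t,z)=z+e^{t\pa_z^2}U_s(z),\qquad v=p=0,\qquad A=A_s .
\]

For $\varrho>0$, let
\[
\cD_\varrho=\{(x,z)\in\C^2:\ |\Im x|<\varrho,\ |\Im z|<\varrho\min(1,\Re z)\}.
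\]
We call a real solution of \eqref{TD} on $[0,T)$ \emph{analytic} if, for each $T'<T$, there is $\varrho>0$ with the following properties. The functions $u$ and $A$ extend to $[0,T']\times\cD_\varrho$, smoothly in $t$ and holomorphically in $(x,z)$. On this set, $A$ and all its derivatives are bounded, and $u-z-A$ and all its derivatives are $O(e^{-\varrho|z|})$. In particular, $u$ is smooth up to the wall. \emph{An analytic solution is determined by its initial value.} This is proved in Appendix \ref{app}, since the uniqueness result of \cite{IV} concerns $x\in\R$ and Gaussian decay in $z$.

\medskip\noindent
The construction has three steps.
\begin{enumerate}
\item We replace $z$ by a material label. If $u$ has H\"older exponent $\alpha$ in $x$, then $v$ has size $k^{1-\alpha}$ at frequency $k$. On the time scale $1/k$, the heat operator absorbs $v\pa_z$ only if $\alpha\ge\frac12$, whereas a power law blow-up of the wall shear requires $\alpha<\frac12$. In material coordinates this term disappears. The diffusion becomes quasilinear, and we write it as a first order system.
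\item We look for the solution as a superposition of modes $e^{\lambda(t-T)+ikx}$ with $\Re\lambda\ge\sigma|k|$, where $0<\sigma<\Im\mu_*$. This set of frequencies is stable under addition. For a given pressure, we prove a resolvent estimate on it that recovers exactly the derivatives lost in the nonlinear terms, uniformly in $\Im\lambda$.
\item The relation $p=|\pa_x|A$ becomes a scalar equation with symbol $|k|^{-1}+I(i\lambda/k)$. We move the source away from the zeroes of this symbol by Cauchy's formula. The zero $\mu_*$ leaves one free coefficient for each large $k$, and we use it to prescribe the pressure at time $T$.
\end{enumerate}
Our main result is the following. Complex powers are always principal values.

\begin{thm}[\textbf{Finite time break-up}]\label{thm:main}
Assume (H1)--(H2), and let $\alpha\in(0,\frac12)$ and $\delta>0$. For all sufficiently small $T>0$ and all $\eps\in(0,1]$, system \eqref{TD} has an analytic solution on $[0,T)$ with the following properties.
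\begin{enumerate}
\item[(i)] At $t=0$, the function $\pa_z(u-V_s)$ and each of its derivatives are $O(\eps e^{-\varrho|z|})$ on $\cD_\varrho$, with $\varrho$ and the constants independent of $\eps$.
\item[(ii)] The functions $u-z$, $A$ and $p$ are bounded and extend continuously to $t=T$.
\item[(iii)] For $|x|\le\pi$ and $\tau=T-t$ small enough,
\begin{align}
\Big|\pa_xp(t,x)-\eps\Re\Big(\tau+\frac{x}{\mu_*}\Big)^{\alpha-1}\Big|&\le\delta\eps\,\tau^{\alpha-1},\label{rate1}\\
\Big|\pa_zu(t,x,0)+\eps\,\frac{\Gamma(\frac12-\alpha)}{\Gamma(1-\alpha)}\Re\Big(\tau+\frac{x}{\mu_*}\Big)^{\alpha-\frac12}\Big|&\le\delta\eps\,\tau^{\alpha-\frac12}.\label{rate2}
\end{align}
\end{enumerate}
In particular, if $\delta<1$, then $\pa_xp(t,0)\to+\infty$ and $\pa_zu(t,0,0)\to-\infty$ as $t\to T$.
\end{thm}

The uniform shear $u=z$ does not satisfy (H2), and the growth rates of its eigenmodes are bounded \cite[Appendix A]{DGV}. It is nevertheless a limit of data that break up.

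\begin{corollary}[\textbf{Break-up near the uniform shear}]\label{cor}
For all integers $m\ge1$ and all $\eps>0$, there is an initial velocity $u_0$ with $\pa_zu_0\ge\frac12$ and
\[
\|u_0-z\|_{W^{m,\infty}(\T\times\R_+)}+\|\pa_zu_0-1\|_{H^m(\T\times\R_+)}\le\eps,
\]
whose analytic solution exists on some interval $[0,T)$ with $T\le\eps$, and satisfies $\pa_xp(t,0)\to+\infty$ and $\pa_zu(t,0,0)\to-\infty$ as $t\to T$.
\end{corollary}

The power laws above are instances of a more general fact: the equations place no restriction on the final singularity of the pressure within the Wiener algebra. For $g=\sum_k g_ke^{ikx}$, we write $\|g\|=\sum_k|g_k|$.

\begin{thm}[\textbf{Prescribed final pressure}]\label{thm:general}
Assume (H1)--(H2). There exist $\sigma,T_0,\eps_0>0$ such that the following holds. Let $0<T\le T_0$ and $K=1/(\sigma T)$. Let $g$ be real, with $\|g\|\le\eps_0$ and $g_k=0$ for $|k|<K$. Then \eqref{TD} has an analytic solution on $[0,T)$ for which $u-z$, $A$ and $p$ are bounded and continuous up to $t=T$, and
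\[
p(T,\cdot)-g\quad\text{is a trigonometric polynomial of degree less than }K .
\]
Moreover, for each $T'<T$, the function $\pa_z(u-\bar u)$ and each of its derivatives are $O(\|g\|e^{-\varrho|z|})$ on $[0,T']\times\cD_\varrho$, with $\varrho>0$ and the constants independent of $g$.
\end{thm}

Every real $g$ with $\|g\|<\infty$ satisfies these assumptions once finitely many modes are removed. For instance, an analytic solution can end with a nowhere differentiable pressure.

Let us be precise about the relation with \cite{Smith}. The solutions of Theorem \ref{thm:main} have the qualitative features of Smith's moderate break-up: continuous pressure, infinite pressure gradient and infinite wall shear. They do not have its scaling. His main scenario involves a real wave speed and a length $\tau^{3/2}$, and ours a complex wave speed and a length $\tau$. We do not prove that his self-similar regime occurs, nor that our singularities persist under perturbation of the data. Note also that the norms in Corollary \ref{cor} carry no weight in $z$. The proof uses a small bump of vorticity far from the wall.

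Section \ref{sec:setting} contains the change of variables and the functional setting. Theorem \ref{thm:general} is proved in Section \ref{sec:construction}. In Section \ref{sec:examples} we deduce Theorem \ref{thm:main} and Corollary \ref{cor}, and we extend the construction to the supersonic and other interaction laws.

\section{The problem in material coordinates}\label{sec:setting}

From now on, $V=V_s$ and $\Lambda=1/T$ is large. We shift time, so that the solution is sought on $[-T,0)$. Unless stated otherwise, constants are independent of $T$, $g$ and the frequencies.

\subsection{Reduction}\label{sec:reduction}

We shall work on the whole half line $t\le0$, so we first extend the shear flow. Fix a strip narrower than the one in (H1). Let $\mathcal O$ be the space of odd holomorphic functions on it, real on $\R$, with finite norm $\sup e^{2\beta|\Re z|}|f(z)|$. All derivatives of $U_s$ of even order at least two belong to $\mathcal O$, and the heat semigroup is bounded on $\mathcal O$ for bounded times. Hence
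\[
Q(t)=e^{t\pa_z^2}U_s-U_s=\int_0^te^{t'\pa_z^2}U_s''\,\dd t'
\]
is smooth from $[0,2]$ to $\mathcal O$. We extend it smoothly to $[-1,2]$, take $\chi\in C_c^\infty(-2,1)$ equal to $1$ on $[-1,0]$, and set
\begin{equation}\label{qbar}
\bar q(t)=\chi(t/T)\,Q(t+T),\qquad \bar f=\pa_t\bar q-V''-\bar q''.
\end{equation}
Primes denote normal derivatives. Since $Q(0)=0$, we have $\|\pa_t^m\bar q\|_{\mathcal O}\le C_mT^{1-m}$ for all $m\ge0$. On $[-T,0]$, the function $V+\bar q$ is the shifted flow $\bar u$, and $\bar f=0$.

We use the semi-Lagrangian coordinates known from the inviscid long wave equations \cite{Zak,Bre}. Let $z=Z(t,x,\zeta)$ be a family of curves carried by the flow, with the wall at $\zeta=0$. Put $H=\pa_\zeta Z$, and let $U,\Omega,J$ be the values of $u,\pa_zu,\pa_z^2u$ at $z=Z$. With the auxiliary force $\bar f$, the equations become
\begin{equation}\label{SL}
\begin{aligned}
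\pa_tH+\pa_x(HU)&=0, &\qquad \pa_tU+U\pa_xU+\pa_xp&=J+\bar f,\\
\pa_\zeta\Omega&=HJ, & H(\pa_t\Omega+U\pa_x\Omega)&=\pa_\zeta(J+\bar f),\qquad J|_{\zeta=0}=\pa_xp .
\end{aligned}
\end{equation}
We treat $H,U,\Omega,J$ as independent unknowns. The relations
\begin{equation}\label{constraints}
\pa_\zeta U=H\Omega,\qquad U|_{\zeta=0}=0
\end{equation}
will be recovered afterwards.

Conversely, given a solution of \eqref{SL}--\eqref{constraints} with $H$ close to $1$, define
\begin{equation}\label{euler}
Z=\int_0^\zeta H,\qquad u(t,x,Z)=U,\qquad v(t,x,Z)=\pa_tZ+U\pa_xZ .
\end{equation}
Then $\pa_z$ corresponds to $H^{-1}\pa_\zeta$, and $\pa_t+u\pa_x+v\pa_z$ to $\pa_t+U\pa_x$. The equation for $H$ means that $\pa_xu+\pa_zv=0$. Also, $u=v=0$ at the wall and $u-z=\int_0^\zeta(\Omega-1)H$. We thus obtain a solution of \eqref{TD} on $[-T,0)$, provided that
\begin{equation}\label{law}
p=|\pa_x|A,\qquad\text{where}\quad A=\int_0^\infty(\Omega-1)H\,\dd\zeta .
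\end{equation}

We now subtract the shear flow. Our unknown is $w=(\eta,q,\theta,j)$. We set $\bar w=(0,\bar q,\bar q',\bar q'')$ and $w+\bar w=(\eta,\tilde q,\tilde\theta,\tilde\jmath)$, and we write
\[
H=1+\eta,\qquad U=V+\tilde q,\qquad \Omega=V'+\tilde\theta,\qquad J=V''+\tilde\jmath .
\]
With $L=\pa_t+V\pa_x$, system \eqref{SL} is equivalent to
\begin{equation}\label{pert}
\begin{aligned}
L\eta+\pa_xq&=f_1, &\qquad Lq+\pa_xp-j&=f_2,\\
\theta'-j&=f_3, & j'-L\theta&=f_4,\qquad j|_{\zeta=0}=\pa_xp,
\end{aligned}
\end{equation}
where $(f_1,f_2,f_3,f_4)=F(w)$ is given by
\begin{equation}\label{F}
F(w)=\Big(-\pa_x(\eta\tilde q),\ \ -\tilde q\,\pa_xq,\ \ V''\eta+\eta\tilde\jmath,\ \ \eta L\tilde\theta+(1+\eta)\tilde q\,\pa_x\theta\Big).
\end{equation}
Observe that $F$ contains no derivative of $w$ with respect to $\zeta$.

\subsection{Spectral analysis of the inviscid problem}

\begin{lemma}\label{lem:I}
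For each $\sigma>0$ there is $R>0$ such that
\[
\Im I(\mu)\ge\frac{\Im\mu}{2|\mu|^2}\qquad\text{if }\Im\mu\ge\sigma\text{ and }|\mu|\ge R .
\]
\end{lemma}

\begin{proof}
Since $V(0)=0$, we have $\int_0^\infty V'(V-\mu)^{-2}=-1/\mu$. Therefore
\begin{equation}\label{Iformula}
I(\mu)=-\frac1\mu-\int_0^\infty\frac{V'-1}{(V-\mu)^2}\,\dd z .
\end{equation}
The inequality $|\mu|\le|V-\mu|(1+|V|/\sigma)$ gives $|(V-\mu)^{-2}-\mu^{-2}|\le C(1+z)^4|\mu|^{-3}$. Hence $I(\mu)=-\mu^{-1}-A_s\mu^{-2}+O(|\mu|^{-3})$. The imaginary part of the first term is $\Im\mu/|\mu|^2$, and that of the others is $O(\Im\mu/|\mu|^3)$.
\end{proof}

Thus $I$ has finitely many zeroes in each half plane $\{\Im\mu\ge\sigma\}$. We fix $\sigma\in(0,\Im\mu_*)$ such that no zero has imaginary part $\sigma$, and we let $\mathcal Z$ be the set of zeroes with $\Im\mu>\sigma$. We then fix $r_0\in(0,\sigma/7)$ such that the closed discs of radius $3r_0$ around the points of $\mathcal Z$ are disjoint and lie in $\{\Im\mu>\sigma\}$.

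A frequency is a pair $\xi=(k,\lambda)\in\Z\times\C$. We always write
\[
s=\Re\lambda,\qquad\text{and for }k\neq0:\quad \mu=\frac{i\lambda}{k},\qquad d=\frac{|\Im\mu|}{|\mu|^2}=\frac{|k|s}{|\lambda|^2},\qquad D=\frac1{|k|}+I(\mu).
\]
For $k>0$ and $\mu_0\in\mathcal Z$, we introduce a disc and a ring,
\[
B_k(\mu_0)=\{\lambda:|\mu-\mu_0|<r_0\},\qquad \cR_k(\mu_0)=\{\lambda:2r_0<|\mu-\mu_0|<3r_0\}.
\]
Let $B_k$ and $\cR_k$ be their unions over $\mu_0$. Let $B_{-k}$, $\cR_{-k}$ be the complex conjugate sets, and $B_0=\cR_0=\emptyset$. The frequencies we use are
\[
\Sigma=\big\{(k,\lambda):\ s\ge\max(\sigma|k|,\Lambda),\ \text{ and }s\ge2\Lambda\text{ if }\lambda\in B_k\big\}.
\]
Clearly $\Sigma+\Sigma\subset\Sigma$. Moreover, for $\Lambda$ large,
\begin{equation}\label{Dlower}
|D|\ge d/C\qquad\text{if }\xi\in\Sigma,\ k\ne0,\ \lambda\notin B_k .
\end{equation}
For $|\mu|\ge R$ this follows from Lemma \ref{lem:I}, by taking imaginary parts. For $|\mu|\le R$, the function $|I|$ is bounded below outside the discs, and $|k|^{-1}\le R/\Lambda$ is small. The factor $d$ cannot be dropped: $|D|$ is comparable to $d$ near the Benjamin--Ono frequencies $\Im\lambda=-k|k|$.

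\subsection{Superpositions of growing modes}

A \emph{density} is a measurable function $f(\xi,\zeta)$ on $\Sigma$, holomorphic in $\zeta$, such that $f(-k,\bar\lambda,\bar\zeta)=\overline{f(k,\lambda,\zeta)}$. It represents the real function
\begin{equation}\label{rep}
f(t,x,\zeta)=\int_\Sigma e^{\lambda t+ikx}f(\xi,\zeta)\,\dd\xi,\qquad t\le0 .
\end{equation}
Here $\dd\xi$ is the product of the counting measure in $k$ and the area measure $\dd^2\lambda$. Products correspond to convolutions, and $\pa_t,\pa_x$ to multiplication by $\lambda,ik$. A nonzero density may represent the zero function. We shall solve \eqref{pert} as an identity between densities, but \eqref{law} only as an identity between functions.

Analyticity in $\zeta$ will be needed to return to the variable $z$. Following \cite{SC,NN}, we use a pencil
\[
\cP=\{\gamma_b(r):\ r>0,\ |b|<b_0\},\qquad \gamma_b(r)=r+ib\tanh r,
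\]
and an $L^1$ norm for the vorticity. With $\rho(\zeta)=e^{\beta\Re\zeta}$, we set
\[
\|f\|_\infty=\sup_{\cP}|f|,\qquad \|f\|_1=\sup_{|b|<b_0}\int_0^\infty|(\rho f)(\gamma_b(r))|\,\dd r .
\]
We fix $b_0\le\pi/12$ so small that $\cP$ stays at positive distance from the edge of the strip defining $\mathcal O$, and that $|\Im V|\le\sigma/2$ on $\cP$. The symbol of $L$ and its square root are
\[
\ell=\lambda+ikV(\zeta),\qquad\kappa=\ell^{1/2}.
\]
For $\xi\in\Sigma$ and $\zeta\in\cP$, they satisfy
\begin{equation}\label{ell}
\Re\ell\ge\frac s2,\qquad |\lambda|\le C(1+|\zeta|)|\ell|,\qquad \Big|\frac{\kappa'}{\kappa}\Big|\le C,\qquad \Re(\kappa\gamma_b')\ge\frac{|\kappa|}2 .
\end{equation}
The first three bounds follow from $|k|\le s/\sigma$, and the last one from $|\arg(\kappa\gamma_b')|\le\pi/3$.

At a given frequency, we measure the unknowns and the sources by
\begin{align*}
|w|&=s^{-1}\big(\|\ell\eta\|_\infty+\|\ell q\|_\infty+\|\ell\theta\|_1+\|\kappa j\|_1+\|\rho\kappa\theta\|_\infty+\|\rho j\|_\infty\big),\\
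|F|&=s^{-1}\big(\|f_1\|_\infty+\|f_2\|_\infty+\|\kappa f_3\|_1+\|f_4\|_1\big).
\end{align*}
In particular,
\begin{equation}\label{basic}
\|\eta\|_\infty+\|q\|_\infty+\|\theta\|_1\le C|w|,\qquad \|\kappa\eta\|_\infty+\|\kappa\theta\|_1+\|j\|_1\le Cs^{1/2}|w| .
\end{equation}
Let $X$ be the Banach space of densities with $\|w\|:=\int_\Sigma|w|\,\dd\xi<\infty$. For scalar functions of $\xi$, the notation $\|\cdot\|$ stands for the norm of $L^1(\Sigma)$.

By Laplace inversion, averaged over $s\in[\Lambda,2\Lambda]$, the function $\bar q$ is represented by the density
\[
\frac{\one_{\{k=0,\ \Lambda\le s\le2\Lambda\}}}{2\pi\Lambda}\int_\R e^{-\lambda t}\bar q(t)\,\dd t .
\]
Integrating by parts, we see that its norm in $\mathcal O$ is at most $C_m\Lambda^{-3}(\Lambda/|\lambda|)^m$ for all $m$. Hence
\begin{equation}\label{wbar}
\int_\Sigma(|\lambda|/s)^m|\bar w|\,\dd\xi\le C_m\Lambda^{-1}\qquad\text{for all }m\ge0 .
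\end{equation}

\section{Construction of the singular solutions}\label{sec:construction}

\subsection{Resolvent estimate}

We first solve \eqref{pert} at one frequency, with the pressure given.

\begin{proposition}\label{prop:res}
Let $\Lambda$ be large, $\xi\in\Sigma$, $p\in\C$ and $|F|<\infty$. The system
\begin{equation}\label{res}
\ell\eta+ikq=f_1,\quad \ell q+ikp-j=f_2,\quad \theta'-j=f_3,\quad j'-\ell\theta=f_4,\quad j(0)=ikp
\end{equation}
has a holomorphic solution $w=\mathcal S(p,F)$, linear in $(p,F)$, such that
\begin{align}
|w|&\le C(|p|+|F|),\label{res1}\\
|\lambda^{1/2}\theta(0)+ikp|&\le Cs\big(|F|+\Lambda^{-1/2}|w|\big).\label{res2}
\end{align}
Here $\theta(0)$ and $j(0)$ are the limits along the paths $\gamma_b$.
\end{proposition}

\begin{proof}
In terms of $\psi_\pm=j\pm\kappa\theta$, the equations for $\theta$ and $j$ read
\[
\psi_\pm'=\pm\kappa\psi_\pm+\phi_\pm,\qquad \psi_+(0)+\psi_-(0)=2ikp,
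\]
where
\begin{equation}\label{phi}
\phi_\pm=f_4\pm\kappa f_3\pm\frac{\kappa'}{2\kappa}(\psi_+-\psi_-).
\end{equation}
Suppose first that $\phi_\pm$ are given, with $\|\phi_\pm\|_1<\infty$. Let $\mathcal K(\zeta)=\int_0^\zeta\kappa$. Integrating along the path $\gamma_b$ through $\zeta$, we define
\[
\psi_+=-e^{\mathcal K}\int_\zeta^\infty e^{-\mathcal K}\phi_+,\qquad
\psi_-=e^{-\mathcal K}\Big(2ikp-\psi_+(0)+\int_0^\zeta e^{\mathcal K}\phi_-\Big).
\]
These functions are holomorphic, and their limits at $0$ do not depend on $b$. Indeed, $\Re\mathcal K\ge0$, and $\iint|\phi_\pm(\gamma_b(r))|\,\dd b\,\dd r$ is finite. So the integrals of $|\phi_\pm|$ over the segments $\cP\cap\{\Re\zeta=r\}$ tend to zero along some sequences $r\to0$ and $r\to\infty$, and Cauchy's theorem applies.

By \eqref{ell}, $\Re\mathcal K$ increases along $\gamma_b$ at a rate at least $|\kappa|/2$. Also $|\kappa|\ge4\beta$ for $\Lambda$ large. On each path we therefore have
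\begin{align*}
|\rho\psi_+|(r)&\le C\int_r^\infty e^{-\frac14\int_r^{r'}|\kappa|}\,|\rho\phi_+|(r')\,\dd r',\\
|\rho\psi_-|(r)&\le|\psi_-(0)|\,e^{-\frac14\int_0^r|\kappa|}+C\int_0^re^{-\frac14\int_{r'}^r|\kappa|}\,|\rho\phi_-|(r')\,\dd r' .
\end{align*}
We take the supremum of these inequalities, and we also integrate them against $|\kappa|\,\dd r$. This gives
\begin{equation}\label{psi}
\sum_\pm\big(\|\rho\psi_\pm\|_\infty+\|\kappa\psi_\pm\|_1\big)\le C\Big(|kp|+\sum_\pm\|\phi_\pm\|_1\Big),\qquad |\psi_+(0)|\le C\|\phi_+\|_1 .
\end{equation}
The last term in \eqref{phi} has $\|\cdot\|_1$ norm at most $C\Lambda^{-1/2}\sum_\pm\|\kappa\psi_\pm\|_1$. A Neumann series thus solves the coupled system, and the left-hand side of the first inequality in \eqref{psi} is at most $Cs(|p|+|F|)$. This is the part of \eqref{res1} that concerns $\theta$ and $j$. The second equation of \eqref{res} then gives $q$, and the first gives $\eta$. Their bounds follow from $|k|\le Cs\le C|\ell|$. Finally, $\psi_+(0)=ikp+\lambda^{1/2}\theta(0)$, so the second inequality in \eqref{psi} yields \eqref{res2}.
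\end{proof}

The formulas show that $\mathcal S$ is measurable in $\xi$ and respects the conjugation symmetry. It therefore acts on densities.

\subsection{The displacement and the nonlinear terms}

Let $w\in X$ and $p\in L^1(\Sigma)$ satisfy $w=\mathcal S(p,F(w))$. Then \eqref{SL} holds as an identity between densities, if we regard functions of $\zeta$ alone as point masses at $\xi=0$. We may apply the Leibniz rule to these identities. Indeed, for fixed $\zeta\in\cP$, the densities of $\eta,\tilde q,\tilde\theta$ and of their first time derivatives are integrable on each set $\{s\le s_0\}$. The same holds after any number of derivatives in $x$ and, by Cauchy's estimates, in $\zeta$.

We compute the displacement. By \eqref{law}, the function $A-A_s$ has the density
\[
a=\int_0^\infty\big(\theta+(V'-1)\eta+\eta\tilde\theta\big)\,\dd\zeta .
\]
From \eqref{SL} we obtain the conservation law
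\[
\pa_t\big((\Omega-1)H\big)+\pa_x\big((\Omega-1)HU\big)=\pa_\zeta(J+\bar f).
\]
We subtract the same identity for the shear flow and integrate in $\zeta$. The result is
\begin{equation}\label{cons}
\lambda a+ik(p+M_0+M_2)=0,
\end{equation}
where
\begin{align*}
M_0&=\int_0^\infty\big((V'-1)(q+V\eta)+V\theta\big)\,\dd\zeta,\\
M_2&=\int_0^\infty\big((V'-1)\eta\tilde q+\tilde\theta\eta(V+\tilde q)+\theta\tilde q+\bar q'q\big)\,\dd\zeta .
\end{align*}
By \eqref{res},
\[
q+V\eta=\frac{\lambda(j-ikp+f_2)}{\ell^2}+\frac{Vf_1}{\ell},\qquad \theta=\frac{j'-f_4}{\ell}.
\]
We insert these expressions in $M_0$ and integrate the term $Vj'/\ell$ by parts, using $V(0)=0$ and $(V/\ell)'=\lambda V'/\ell^2$. We find
\[
M_0=p\,\mu\int_0^\infty\frac{V'-1}{(V-\mu)^2}\,\dd\zeta+M_1,\qquad
M_1=\int_0^\infty\Big(-\frac{\lambda j}{\ell^2}+(V'-1)\Big(\frac{\lambda f_2}{\ell^2}+\frac{Vf_1}{\ell}\Big)-\frac{Vf_4}{\ell}\Big)\dd\zeta .
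\]
Together with \eqref{Iformula} and \eqref{cons}, this gives, for $k\neq0$,
\begin{equation}\label{a}
a=-I(\mu)\,p+G(w),\qquad G(w):=\frac{M_1+M_2}{\mu}.
\end{equation}
The formulas for $M_1$ and $M_2$, with $(f_1,\dots,f_4)=F(w)$, make sense for every $w\in X$. We use them to define $G(w)$ in general, and we set $G(w)=0$ for $k=0$. The next lemma shows that $G$ contains the same factor $d$ as the lower bound \eqref{Dlower}. This is why the two derivatives in $\pa_x|\pa_x|A$ cause no loss.

\begin{lemma}\label{lem:NL}
For $w\in X$, let $n=|w|+|\bar w|$ and
\[
N=\Lambda^{-1/2}|w|+|w|*n+|w|*n*n .
\]
Then $|F(w)|\le CN$ and $|G(w)|\le Cd\,N$ on $\Sigma$. On the ball $\|w\|\le r\le1$, the maps $F$ and $G/d$ are Lipschitz for the integrated norms, with constant $C(\Lambda^{-1/2}+r)$.
\end{lemma}

\begin{proof}
Consider a product whose factors have frequencies $\xi_i$, and index all quantities accordingly. Then
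\[
s=\sum s_i,\qquad \ell=\sum\ell_i,\qquad |\kappa|\le\sum|\kappa_i| .
\]
Each term of $f_1$, $f_2$ and $f_4$ contains exactly one operator $\pa_x$ or $L$, which costs at most $Cs$. Its factors are estimated by the first inequality in \eqref{basic}. For $f_3$, the second inequality in \eqref{basic} gives $\|\kappa V''\eta\|_1\le Cs^{1/2}|w|$, and
\[
\|\kappa\,\eta_1\tilde\jmath_2\|_1\le\|\kappa_1\eta_1\|_\infty\|\tilde\jmath_2\|_1+\|\eta_1\|_\infty\|\kappa_2\tilde\jmath_2\|_1\le C\big(\sqrt{s_1s_2}+s_2\big)|w_1|\,n_2 .
\]
Hence $|F(w)|\le CN$.

Next, we use $|\lambda|\le C(1+\zeta)|\ell|$. Powers of $\zeta$ are absorbed by $\rho$ or by the decay of $V'-1$, so that
\[
|\lambda M_1|\le C\big(\|j\|_1+s|F(w)|\big)\le CsN .
\]
In $M_2$, we bound $|\lambda|$ by $C(1+\zeta)\sum|\ell_i|$ and put each $\ell_i$ on the corresponding factor, at the cost $s_i$. Every term contains $V'-1$ or a vorticity factor, which makes it integrable in $\zeta$. Thus $|\lambda M_2|\le CsN$, and $|G(w)|\le C|k|s|\lambda|^{-2}N=Cd\,N$. All these estimates are multilinear, so they also apply to differences. With \eqref{wbar}, this gives the Lipschitz bound.
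\end{proof}

\subsection{The pressure-displacement relation}

By \eqref{a}, we have $|k|^{-1}p-a=Dp-G$. Condition \eqref{law} therefore requires that $Dp-G$ represent the zero function. For $g$ as in Theorem \ref{thm:general}, let $p^0$ be the density given for $k>0$ by
\[
p^0(k,\lambda)=g_k\,\frac{\one_{\cR_k(\mu_*)}(\lambda)}{|\cR_k(\mu_*)|},
\]
and vanishing for $k=0$. It is supported in $\Sigma$, because $g_k=0$ for $|k|<K=\Lambda/\sigma$. By the mean value property, it represents the inviscid wave $2\Re\sum_{k\ge K}g_ke^{ik(x-\mu_*t)}$.

\begin{lemma}\label{lem:p}
Let $G$ be a scalar density that vanishes for $k=0$, with $G/d\in L^1(\Sigma)$. There is a density $p=\mathcal Q(g,G)$, linear in $(g,G)$ and vanishing for $k=0$, such that
\begin{align}
\int e^{\lambda t}(Dp-G)\,\dd^2\lambda&=0\qquad\text{for }k\ne0,\ t\le0,\label{p1}\\
\int p\,\dd^2\lambda&=g_k\qquad\text{for }|k|\ge K,\label{p2}
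\end{align}
and
\begin{equation}\label{p3}
|p-p^0|\le C\frac{|G|}d+C\,\frac{\one_{\cR_k}}{|\cR_k|}\Big(\int\frac{|G|}{d}\,\dd^2\lambda+\frac{|g_k|}{K}\Big).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, we may take $k>0$. We move the part of $G$ carried by the discs to the rings:
\[
G^\sharp(\lambda)=\one_{\{\lambda\notin B_k\}}G(\lambda)+\sum_{\mu_0\in\mathcal Z}\frac{\one_{\cR_k(\mu_0)}(\lambda)}{|\cR_k(\mu_0)|}\int_{B_k(\mu_0)}\frac{\lambda+ik\mu_0}{\lambda-\lambda'}\,G(\lambda')\,\dd^2\lambda' .
\]
The kernel is bounded by $2$. Cauchy's formula on each circle of the ring gives
\[
\int e^{\lambda t}G^\sharp\,\dd^2\lambda=\int e^{\lambda t}G\,\dd^2\lambda .
\]
The density $G^\sharp$ is still supported in $\Sigma$. Indeed, if $B_k(\mu_0)$ contains a frequency of $\Sigma$, then $k(\Im\mu_0+r_0)\ge2\Lambda$. As $7r_0<\Im\mu_0$, it follows that $s\ge k(\Im\mu_0-3r_0)\ge\Lambda$ on $\cR_k(\mu_0)$.

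For $k<K$, we set $p=G^\sharp/D$. For $k\ge K$, we set
\[
p=\frac{G^\sharp}D+\Big(g_k-\int\frac{G^\sharp}D\,\dd^2\lambda\Big)h_k,\qquad
h_k=\one_{\cR_k(\mu_*)}\,\frac ID\,\Big(\int_{\cR_k(\mu_*)}\frac ID\,\dd^2\lambda\Big)^{-1}.
\]
On the rings, $d$ is comparable to $1$. By \eqref{Dlower}, $I/D=1+O(1/K)$ on $\cR_k(\mu_*)$, so $h_k$ is well defined, and \eqref{p2} and \eqref{p3} follow. Finally, the average of $e^{\lambda t}I(\mu)$ over $\cR_k(\mu_*)$ is $e^{-ik\mu_*t}I(\mu_*)=0$. Hence $\int e^{\lambda t}Dh_k\,\dd^2\lambda=0$, which gives \eqref{p1}.
\end{proof}

\subsection{The fixed point}

\begin{proposition}\label{prop:fix}
If $\delta_0:=\Lambda^{-1/2}+\|g\|$ is small enough, there exist $w\in X$ and $p\in L^1(\Sigma)$ such that
\[
w=\mathcal S(p,F(w)),\qquad p=\mathcal Q(g,G(w)).
\]
For all $m\ge0$ and $\tau>0$, they satisfy
\begin{align}
\int_\Sigma(|\lambda|/s)^m(|w|+|p|)\,\dd\xi&\le C_m\|g\|,\label{fix1}\\
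\int_\Sigma\min(1,\tau s)^{1/2}\big(N+|p-p^0|\big)\,\dd\xi&\le C\delta_0\sum_k\min(1,\tau|k|)^{1/2}|g_k| ,\label{fix2}
\end{align}
where $C$ does not depend on $\tau$.
\end{proposition}

\begin{proof}
Consider the map $w\mapsto\mathcal S\big(\mathcal Q(g,G(w)),F(w)\big)$. By \eqref{res1} and \eqref{p3}, its value at $0$ has norm at most $C_0\|g\|$. By Lemma \ref{lem:NL}, it is $C\delta_0$-Lipschitz on the ball of radius $2C_0\|g\|$. It thus has a fixed point in this ball, and \eqref{fix1} holds for $m=0$.

Let $\varpi\ge0$ be a bounded weight on $\Sigma$ such that $\varpi(\xi_1+\xi_2)\le\varpi(\xi_1)+\varpi(\xi_2)$. Write $\|f\|_\varpi=\int\varpi|f|\,\dd\xi$. From the definition of $N$ and from \eqref{res1},
\begin{equation}\label{tame}
\|N\|_\varpi\le C\delta_0\|w\|_\varpi+C\|w\|\,\|\bar w\|_\varpi,\qquad \|w\|_\varpi\le C\big(\|p\|_\varpi+\|N\|_\varpi\big),
\end{equation}
with $C$ independent of $\varpi$.

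First take $\varpi=\min\big((|\lambda|/s)^m,\varpi_0\big)$, where $\varpi_0$ is a constant. This weight is admissible, because $|\lambda_1+\lambda_2|/(s_1+s_2)\le\max_i|\lambda_i|/s_i$. It is bounded by $C_m$ on the rings, so \eqref{p3} gives $\|p\|_\varpi\le C\|N\|_\varpi+C_m\|g\|$. With \eqref{wbar} and \eqref{tame}, we obtain
\[
\|w\|_\varpi\le C\delta_0\|w\|_\varpi+C_m\|g\|,
\]
where $C$ does not depend on $m$. We absorb the first term and let $\varpi_0\to\infty$. This proves \eqref{fix1}.

Now take $\varpi=\varpi(s)=\min(1,\tau s)^{1/2}$, and let $[g]$ be the sum in \eqref{fix2}. Since $\bar w$ is supported in $\{s\le2\Lambda\}$ and $w$ in $\{s\ge\Lambda\}$, we have $\|w\|\,\|\bar w\|_\varpi\le2\|\bar w\|\,\|w\|_\varpi$. Hence $\|N\|_\varpi\le C\delta_0\|w\|_\varpi$. On $\cR_k$ we have $\varpi(s)\le C\varpi(|k|)$, while $\varpi(|k|)\le C\varpi(s)$ on all of $\Sigma$. So \eqref{p3} gives
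\[
\|p-p^0\|_\varpi\le C\|N\|_\varpi+C\delta_0[g],\qquad \|p^0\|_\varpi\le C[g].
\]
By \eqref{tame}, $\|w\|_\varpi\le C[g]$, and \eqref{fix2} follows.
\end{proof}

\subsection{Conclusion}

We now prove Theorem \ref{thm:general}. Let $(w,p)$ be given by Proposition \ref{prop:fix}. Then \eqref{SL} holds, and \eqref{law} follows from \eqref{a} and \eqref{p1}. By \eqref{p2}, the Fourier coefficients of $p$ at the final time $t=0$ are $g_k$ for $|k|\ge K$. It remains to check \eqref{constraints} and the regularity in the variable $z$.

\medskip\noindent
\emph{The constraints.} Fix $\zeta\in\cP$, and let
\[
E=\pa_\zeta U-H\Omega=q'-\theta-\eta(V'+\tilde\theta).
\]
By Cauchy's estimates and \eqref{basic}, its density is in $L^1(\Sigma)$. By \eqref{SL}, both $\pa_\zeta U$ and $H\Omega$ solve $\pa_tf+\pa_x(Uf)=\pa_\zeta(J+\bar f)$. Therefore $\ell E=-ik\,\tilde q*E$. This gives $\|E\|\le C\delta_0\|E\|$, so $E=0$.

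In the same way, the second equation of \eqref{res} gives
\[
\|q(\cdot,\zeta)\|\le\int_\Sigma\frac2s\,|j(\xi,\zeta)-ikp|\,\dd\xi+C\delta_0\|q(\cdot,\zeta)\| .
\]
The integral tends to zero as $\zeta\to0^+$, by dominated convergence. Hence $U|_{\zeta=0}=0$.

\medskip\noindent
\emph{Return to the variable $z$.} Since $E=0$, we have two expressions for $Z-\zeta$:
\begin{equation}\label{Z}
Z-\zeta=\int_0^\zeta\eta=q-\int_0^\zeta\big(\theta+(V'-1)\eta+\eta\tilde\theta\big).
\end{equation}
For $t\le0$ and $|\Im x|\le\sigma|t|$, the exponential in \eqref{rep} has modulus at most $1$. Using the first expression for $|\zeta|\le1$ and the second for $|\zeta|\ge1$, we find
\begin{equation}\label{Zbound}
|H-1|\le C\|g\|,\qquad |Z-\zeta|\le C\|g\|\min(1,|\zeta|)\qquad\text{on }\cP .
\end{equation}
For real $x$, the map $Z(t,x,\cdot)$ is thus a bi-Lipschitz bijection of $\R_+$. The functions $q$, $Z-\zeta$, $A$ and $p$ are bounded and continuous up to $t=0$, by dominated convergence. The same is then true of $u-z$.

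Now fix $\tau\in(0,T]$, and restrict to $-T\le t\le-\tau$ and $|\Im x|\le\sigma\tau/2$. In the rest of the proof, the constants in $O(\cdot)$ may depend on $T$, $\tau$ and the order of differentiation. The exponential in \eqref{rep} is bounded by $e^{-s\tau/2}$. By \eqref{fix1}, all derivatives in $(t,x)$ of $\eta$, $q$, $\rho\theta$, $\rho j$, $p$ and $A-A_s$ are $O(\|g\|)$, uniformly on $\cP$. By \eqref{Z}, those of $Z-\zeta$ are $O(\|g\|\min(1,|\zeta|))$.

Write $z_\flat=\min(1,\Re z)$. Choose $c>0$ such that the disc $\{|\zeta-z|\le2cz_\flat\}$ lies in $\cP$ whenever $|\Im z|<cz_\flat$. If $\eps_0$ is small, \eqref{Zbound} and Rouch\'e's theorem show that $Z(t,x,\zeta)=z$ has exactly one root in $\{|\zeta-z|<cz_\flat\}$. This root is holomorphic in $(x,z)$ and smooth in $t$. By implicit differentiation, $\zeta-z$ and all its derivatives in $(t,x)$ are $O(\|g\|z_\flat)$. Indeed, each $\pa_\zeta$ in the chain rule costs $C/z_\flat$ by Cauchy's estimates, and it comes with a derivative of the root, which is $O(z_\flat)$.

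The same argument applies to $\pa_zu=\Omega(t,x,\zeta)$ and $\pa_z^2u=J(t,x,\zeta)$. It shows that $\pa_z(u-\bar u)$, $\pa_z^2(u-\bar u)$ and all their derivatives in $(t,x)$ are $O(\|g\|e^{-\beta\Re z})$. By Section \ref{sec:reduction}, $u$ solves \eqref{TD}. Higher derivatives in $z$ are then estimated by induction, from
\[
\pa_z^3(u-\bar u)=\pa_t\pa_z(u-\bar u)+u\,\pa_x\pa_zu+v\,\pa_z^2u .
\]
Each step loses at most a power of $|z|$. So all derivatives of $\pa_z(u-\bar u)$ are $O(\|g\|e^{-\beta\Re z/2})$. Since $u-z-A=-\int_z^\infty(\pa_zu-1)$, the solution is analytic. This completes the proof of Theorem \ref{thm:general}.

\section{Examples of break-up}\label{sec:examples}

\subsection{Power law singularities}

We prove Theorem \ref{thm:main}. We apply the construction to the real function $g$ defined by
\[
g_k=\eps\,c_\alpha k^{-1-\alpha}\quad(k\ge K),\qquad\text{where}\quad 2ic_\alpha\Gamma(1-\alpha)(-i\mu_*)^{\alpha-1}=1 .
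\]
Then $\|g\|\le C_\alpha\eps T^\alpha$, so $\delta_0\le C_\alpha T^\alpha$ is small with $T$. Statements (i) and (ii) follow from Theorem \ref{thm:general}. Since $0<\alpha<\frac12$, the sum in \eqref{fix2} is at most $C_\alpha\eps\tau^\alpha$.

Let $t=-\tau$. The pressure gradient has the density $ikp$. The wall shear is $\pa_z\bar u|_{z=0}$, which is bounded, plus the function with density $\theta(\xi,0)$. By \eqref{res2} and Lemma \ref{lem:NL},
\[
|ikp-ikp^0|\le Cs\,|p-p^0|,\qquad |\theta(\xi,0)+ik\lambda^{-1/2}p^0|\le Cs^{1/2}\big(N+|p-p^0|\big).
\]
Both $s\tau e^{-s\tau}$ and $(s\tau)^{1/2}e^{-s\tau}$ are bounded by $\min(1,\tau s)^{1/2}$. By \eqref{fix2}, these two differences represent functions bounded respectively by
\begin{equation}\label{errors}
C_\alpha T^\alpha\eps\,\tau^{\alpha-1}\qquad\text{and}\qquad C_\alpha T^\alpha\eps\,\tau^{\alpha-\frac12}.
\end{equation}
We take $T$ so small that $C_\alpha T^\alpha\le\delta/2$.

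Put $y=x+\mu_*\tau$. By the mean value property, the densities $ikp^0$ and $-ik\lambda^{-1/2}p^0$ represent
\[
2\eps\Re\Big(ic_\alpha\sum_{k\ge K}k^{-\alpha}e^{iky}\Big)\qquad\text{and}\qquad
-2\eps\Re\Big(ic_\alpha(-i\mu_*)^{-\frac12}\sum_{k\ge K}k^{-\alpha-\frac12}e^{iky}\Big).
\]
For $0<\vartheta<1$, the classical expansion of the polylogarithm gives
\[
\sum_{k\ge1}k^{-\vartheta}e^{iky}=\Gamma(1-\vartheta)(-iy)^{\vartheta-1}+O(1),\qquad \Im y>0,\quad|y|\le\tfrac32\pi .
\]
We have $-iy=(-i\mu_*)(\tau+x/\mu_*)$. Both $-iy$ and $-i\mu_*$ have positive real part, so the principal powers factor in the same way. With our choice of $c_\alpha$, the two expressions are therefore
\[
\eps\Re\Big(\tau+\frac x{\mu_*}\Big)^{\alpha-1}\qquad\text{and}\qquad-\eps\,\frac{\Gamma(\frac12-\alpha)}{\Gamma(1-\alpha)}\Re\Big(\tau+\frac x{\mu_*}\Big)^{\alpha-\frac12},
\]
up to terms that remain bounded as $\tau\to0$. Together with \eqref{errors}, this proves \eqref{rate1} and \eqref{rate2}. The last assertion of the theorem follows from $\Gamma(\frac12-\alpha)>\Gamma(1-\alpha)$.

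\subsection{Unstable profiles near the uniform shear}\label{sec:couette}

We prove Corollary \ref{cor}. For a large height $Y$, let $V_Y=z+U_Y$, where
\[
U_Y(z)=\frac{c_0}Y\int_0^z\Big(e^{-(y-Y)^2}+e^{-(y+Y)^2}\Big)\dd y,\qquad \frac1{c_0}=2\int_\R\frac{y^2e^{-y^2}}{1+y^2}\,\dd y .
\]
This profile satisfies (H1) and $V_Y'\ge1$. Moreover, $\|U_Y\|_{W^{m,\infty}}+\|U_Y'\|_{H^m}\le C_m/Y$. Let $I_Y$ be the associated function $I$. By \eqref{Iformula} and dominated convergence,
\[
Y\,I_Y(Y+\omega)\ \xrightarrow[Y\to\infty]{}\ -1-c_0\int_\R\frac{e^{-y^2}}{(y-\omega)^2}\,\dd y=-1+2c_0\int_\R\frac{y\,e^{-y^2}}{y-\omega}\,\dd y,
\]
locally uniformly in $\{\Im\omega>0\}$. The limit vanishes at $\omega=i$ by the choice of $c_0$, and it tends to $-1$ as $\Im\omega\to\infty$. By Hurwitz's theorem, $I_Y$ has a zero near $Y+i$ for large $Y$. Thus (H2) holds. The corollary follows from Theorem \ref{thm:main}, by choosing first $Y$ large, then $T$ small, and finally the amplitude small.

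\subsection{Other interaction laws}

Smith's prediction concerns any pressure-displacement law, and our construction also depends very little on it. Let us replace $p=|\pa_x|A$ by the relation $A_k=\mathfrak m(k)\,p_k$ between the Fourier coefficients with $k\ne0$. Assume that
\[
\mathfrak m(-k)=\overline{\mathfrak m(k)},\qquad \Im\mathfrak m(k)\ge0\ \text{ for }k>0,\qquad \lim_{k\to\infty}\mathfrak m(k)=0 .
\]
This covers supersonic flow ($p=-\pa_xA$), wall jets ($p=-\pa_x^2A$) and condensed flow ($A$ constant). The law enters Sections \ref{sec:setting}--\ref{sec:examples} only through $D$, which becomes $\mathfrak m(k)+I(\mu)$. The proof of \eqref{Dlower} is unchanged. In Lemma \ref{lem:p}, the factor $1/K$ becomes $\sup_{k\ge K}|\mathfrak m(k)|$, which we add to $\delta_0$ and which tends to zero with $T$. Hence the solutions described in Theorems \ref{thm:main} and \ref{thm:general} and in Corollary \ref{cor} exist for all these laws. We prove uniqueness only for \eqref{TD}.

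\appendix
\section{Uniqueness of analytic solutions}\label{app}

We use the frequency dependent lifting of Iyer and Vicol \cite{IV}, together with a shift in $z$ that removes the need for Gaussian weights. The notation is independent of the previous sections.

For an analytic solution, let $r=u-z-A$, $\psi=\int_z^\infty r$ and $B=\psi|_{z=0}$. Then $v=-z\pa_xA-\pa_x(B-\psi)$, and \eqref{TD} gives
\begin{align*}
\pa_tA+\pa_x|\pa_x|A&=\pa_x\big(B-\tfrac12A^2\big),\qquad r|_{z=0}=-A,\\
\pa_tr+z\big(\pa_x-(\pa_xA)\pa_z\big)r-\pa_z^2r&=-\pa_x\big(Ar+\tfrac12r^2+\psi\big)+\pa_x(B-\psi)\,\pa_zr .
\end{align*}
Consider two analytic solutions with the same initial value. Fix $T'<T$ and a value $\varrho\le\frac12$ that is admissible for both. Let $\chi(y)\in[0,1]$ be smooth, equal to $0$ on $[0,2]$ and to $1$ for large $y$, with $\|\chi'\|_{L^\infty}$ small. Set
\[
a=A_2-A_1,\qquad \phi(t,x,y)=(r_2-r_1)\big(t,x,y-\chi(y)A_1(t,x)\big),\qquad h=1-\chi'A_1 .
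\]
These functions are holomorphic for $|\Im x|\le2\tau_0$, if $\tau_0$ is so small that $2\tau_0<\varrho$ and $|\Im A_1|<\varrho$ there.

In the variables $(t,x,y)$, the operator $z(\pa_x-(\pa_xA_1)\pa_z)$ equals $y\pa_x$ plus a first order operator with bounded coefficients. In the equation for the difference, the terms containing $a$ or $B_2-B_1$ have exponentially decaying coefficients. Also, $\phi\mapsto\int_y^\infty h\phi$ is bounded on $L^2(e^{\varrho y}\dd y)$. Denote the norm of this space by $\|\cdot\|$. We obtain
\begin{align*}
\pa_t\phi+y\pa_x\phi-\pa_y(h^{-2}\pa_y\phi)&=P_0(\phi,a)+\pa_xP_1(\phi,a)+P_2\,\pa_y\phi,\\
\pa_ta+\pa_x|\pa_x|a&=\pa_xP_3(\phi,a),\qquad\phi|_{y=0}=-a .
\end{align*}
Here the $P_i(t,x)$ are linear operators, uniformly bounded for the norms $\|\phi\|$ and $|a|$, and holomorphic for $|\Im x|\le2\tau_0$. Their Fourier coefficients are therefore $O(e^{-2\tau_0|k|})$ in operator norm.

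Let $\langle k\rangle=1+|k|$ and $\varphi_k=\phi_k+a_ke^{-\langle k\rangle y}$, so that $\varphi_k|_{y=0}=0$. For $\tau=\tau_0-Mt\ge0$, define
\[
E_m=\sum_k\langle k\rangle^me^{2\tau\langle k\rangle}\big(\|\varphi_k\|^2+|a_k|^2\big),\qquad \mathcal E=\sum_ke^{2\tau\langle k\rangle}\|\pa_y\varphi_k\|^2 .
\]
We perform the energy estimate for $E_0$. The operators $y\pa_x$ and $\pa_x|\pa_x|$ are skew-adjoint. By Young's inequality, the $P_i$ are bounded for the weights in $E_0$ and $E_1$. Multiplication by $h^{-2}-1$ has norm at most $\frac12$ if $\chi'$ is small enough. The lifting satisfies $\|\pa_y(a_ke^{-\langle k\rangle y})\|^2\le C\langle k\rangle|a_k|^2$. Its time derivative contains the only term with two derivatives in $x$. Since $|\varphi_k(y)|\le y^{1/2}\|\pa_y\varphi_k\|$, this term is controlled by
\[
k^2|a_k|\int_0^\infty e^{-\langle k\rangle y}|\varphi_k|\,e^{\varrho y}\,\dd y\le C\langle k\rangle^{1/2}|a_k|\,\|\pa_y\varphi_k\| .
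\]
Altogether,
\[
\tfrac12E_0'+ME_1+\tfrac12\mathcal E\le CE_1+C(E_1\mathcal E)^{1/2},
\]
with $C$ independent of $M$. For $M$ large, $E_0$ is nonincreasing, and so it vanishes for $t\le\tau_0/M$. Repeating the argument, we find that the two solutions agree on $[0,T']$.

{\small
\begin{thebibliography}{99}

\bibitem{AO} D.~Albritton and W.~J. Ogden, \emph{Remarks on the complex Euler equations}, arXiv:2310.03120.

\bibitem{Bre} Y.~Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity, 12 (1999).

\bibitem{BRS} R.~V. Brotherton-Ratcliffe and F.~T. Smith, \emph{Complete breakdown of an unsteady interactive boundary layer (over a surface distortion or in a liquid layer)}, Mathematika, 34 (1987).

\bibitem{CO} R.~E. Caflisch and O.~F. Orellana, \emph{Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal., 20 (1989).

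\bibitem{CINT} C.~Cao, S.~Ibrahim, K.~Nakanishi and E.~S. Titi, \emph{Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics}, Comm. Math. Phys., 337 (2015).

\bibitem{CGIM} C.~Collot, T.-E. Ghoul, S.~Ibrahim and N.~Masmoudi, \emph{On singularity formation for the two-dimensional unsteady Prandtl system around the axis}, J. Eur. Math. Soc., 24 (2022).

\bibitem{DGV} H.~Dietert and D.~G\'erard-Varet, \emph{On the ill-posedness of the triple deck model}, SIAM J. Math. Anal., 54 (2022); arXiv:2105.02053.

\bibitem{DWWZ} M.~Dong, C.~Wang, Q.~Wu and Z.~Zhang, \emph{On the classical solution for the steady triple-deck equations}, arXiv:2508.12965.

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations, 73 (1988).

\bibitem{EE} W.~E and B.~Engquist, \emph{Blowup of solutions of the unsteady Prandtl's equation}, Comm. Pure Appl. Math., 50 (1997).

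\bibitem{GIM} D.~G\'erard-Varet, S.~Iyer and Y.~Maekawa, \emph{Improved well-posedness for the triple-deck and related models via concavity}, J. Math. Fluid Mech., 25 (2023); arXiv:2205.15829.

\bibitem{IM} S.~Iyer and Y.~Maekawa, \emph{Local rigidity of the Couette flow for the stationary triple-deck equations}, arXiv:2405.10532.

\bibitem{IV} S.~Iyer and V.~Vicol, \emph{Real analytic local well-posedness for the triple deck}, Comm. Pure Appl. Math., 74 (2021); arXiv:1905.07640.

\bibitem{KVW} I.~Kukavica, V.~Vicol and F.~Wang, \emph{The van Dommelen and Shen singularity in the Prandtl equations}, Adv. Math., 307 (2017).

\bibitem{LWBS} L.~Li, J.~D.~A. Walker, R.~I. Bowles and F.~T. Smith, \emph{Short-scale break-up in unsteady interactive layers: local development of normal pressure gradients and vortex wind-up}, J. Fluid Mech., 374 (1998).

\bibitem{NN} T.~T. Nguyen and T.~T. Nguyen, \emph{The inviscid limit of Navier--Stokes equations for analytic data on the half-space}, Arch. Ration. Mech. Anal., 230 (2018).

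\bibitem{PSW} V.~J. Peridier, F.~T. Smith and J.~D.~A. Walker, \emph{Vortex-induced boundary-layer separation. Part 2. Unsteady interacting boundary-layer theory}, J. Fluid Mech., 232 (1991).

\bibitem{SC} M.~Sammartino and R.~E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. I}, Comm. Math. Phys., 192 (1998).

\bibitem{Smith} F.~T. Smith, \emph{Finite-time break-up can occur in any unsteady interacting boundary layer}, Mathematika, 35 (1988).

\bibitem{TC} O.~R. Tutty and S.~J. Cowley, \emph{On the stability and the numerical solution of the unsteady interactive boundary-layer equation}, J. Fluid Mech., 168 (1986).

\bibitem{VDS} L.~L. van Dommelen and S.~F. Shen, \emph{The spontaneous generation of the singularity in a separating laminar boundary layer}, J. Comput. Phys., 38 (1980).

\bibitem{Wong} T.~K. Wong, \emph{Blowup of solutions of the hydrostatic Euler equations}, Proc. Amer. Math. Soc., 143 (2015).

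\bibitem{Zak} V.~E. Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl., 14 (1980).

\end{thebibliography}
}
\end{document}
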